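\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimal hypersurfaces for non-bumpy metrics]{On Finiteness and
Compactness of Minimal Hypersurfaces for Non-Bumpy Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bumpy metric on a closed manifold of dimension three to seven has only
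finitely many embedded minimal hypersurfaces of bounded area and index. We ask
what remains of this when degenerate hypersurfaces cannot be perturbed away,
either because the metric varies in a family or because it is a given analytic
metric.

We prove that, outside a set of metrics of infinite codimension, every closed
immersed minimal submanifold is isolated. In ambient dimensions three, four and
six we deduce that finiteness holds for every member of a generic family with any
finite number of parameters. In the same dimensions we prove that, for every real
analytic metric, bounds on area and index imply a curvature bound. In particular,
embedded minimal surfaces of fixed genus in a closed hyperbolic three-manifold
have uniformly bounded curvature. Examples show that the curvature bound fails for
smooth metrics, and that our local argument breaks down in dimensions five and
seven.
\end{abstract}

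\maketitle

\section{Introduction}

A classical theorem of Choi and Schoen \cite{CS} says that embedded minimal
surfaces of fixed genus in a closed three-manifold of positive Ricci curvature
form a compact set in the smooth topology. Without a curvature assumption, Anderson
\cite{And} and White \cite{Wh87} showed that a sequence with bounded genus and
area still has a smooth subsequential limit. The convergence may, however, have
multiplicity, with several sheets joined by shrinking necks. Sharp \cite{Sh}
proved the corresponding statement for hypersurfaces of bounded area and Morse
index in ambient dimensions three to seven.

In these theorems, a limit of distinct hypersurfaces carries a Jacobi field, at
least on a double cover. For a generic, or \emph{bumpy}, metric there are no such
fields, by theorems of White \cite{Wh91,Wh17}. Bumpy metrics therefore have only
finitely many minimal hypersurfaces of bounded area and index. This fact is a
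basic tool of min-max theory \cite{MN,Zh}. In three-manifolds of positive scalar
curvature the area bound can be dropped, as shown by Carlotto \cite{Ca} and by
Chodosh, Ketover and Maximo \cite{CKM}.

There are two natural situations in which bumpiness is not available. Along a
path of metrics, minimal hypersurfaces are born and die, and no perturbation of
the path removes the resulting Jacobi fields. Does finiteness nevertheless hold
for \emph{every} member of a generic family? Secondly, many metrics of interest,
such as hyperbolic ones, are real analytic but are not known to be bumpy. Can
necks pinch off in a fixed analytic metric? We are not aware of an answer to
either question, even in dimension three. In this paper we answer both in
dimensions three, four and six: finiteness holds outside a set of metrics of
infinite codimension, and necks never pinch off in an analytic metric. We do not
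settle dimensions five and seven, where a new phenomenon occurs.

Our arguments have several precursors. Tougeron \cite{To} proved that non-isolated
critical points have infinite codimension among germs of functions of finitely
many variables, and we adapt his device of perturbing at successively higher
orders. His theorem does not apply directly, because varying the metric need not
produce all jets of the reduced area function. For closed geodesics, perturbations
of higher jets were studied by Klingenberg and Takens \cite{KT}.

Foliations near a degenerate stable hypersurface, and the barrier arguments they
permit, appear in work of Bray, Brendle and Neves \cite{BBN} and of Song
\cite{So}. Closest to our treatment of necks is the paper of Wang and Zhou
\cite{WZ}. For particular rotationally symmetric metrics on spheres, they exclude
minimal hypersurfaces near a double copy of a degenerate stable equator by
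comparing the size of the necks with the distance between the sheets. We make a
comparison of this kind for arbitrary metrics and multiplicities.

\subsection{Main results.}

Let $M$ be a closed smooth manifold and $\mathcal G(M)$ its space of smooth
Riemannian metrics. For a finite dimensional manifold $X$, we give the space
$C^\infty(X,\mathcal G(M))$ of smooth families the topology of smooth convergence
on compact subsets of $X\times M$. This is a Baire space. We use the notion of
codimension introduced by Greilhuber and Kepplinger \cite{GK} under the name
transversality codimension.

\begin{definition}
A set $\mathcal B\subseteq\mathcal G(M)$ has \emph{infinite codimension} if, for
each finite dimensional manifold $X$, the families whose image misses $\mathcal B$
contain a dense $G_\delta$ subset of $C^\infty(X,\mathcal G(M))$.
\end{definition}

Let $\Sigma$ be a closed connected manifold with $1\leq\dim\Sigma<\dim M$. A
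minimal immersion $\iota:\Sigma\to(M,g)$ is \emph{isolated} if all minimal
immersions sufficiently close to it in $C^\infty$ are reparametrizations of
$\iota$. Multiple covers are allowed. Let $\mathcal B(M)$ be the set of metrics
that admit a non-isolated minimal immersion of some such $\Sigma$.

\begin{theorem}\label{thm:isolated}
For every closed manifold $M$, the set $\mathcal B(M)$ has infinite codimension.
The analogous statement holds within each conformal class.
\end{theorem}

Isolation says nothing about sequences that converge with multiplicity, so
finiteness needs a second argument. Write $\mathcal M_g(\Lambda,I)$ for the set of
closed, connected, embedded minimal hypersurfaces of $(M,g)$ with area at most
$\Lambda$ and Morse index at most $I$. If $\dim M=3$, write
$\mathcal M'_g(\Lambda,I)$ for the set obtained by replacing the index bound with
the bound $\chi\geq-I$ on the Euler characteristic.

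\begin{theorem}\label{thm:finite}
Let $\dim M\in\{3,4,6\}$ and $g\notin\mathcal B(M)$. Then
$\mathcal M_g(\Lambda,I)$ is finite for all $\Lambda$ and $I$, and so is
$\mathcal M'_g(\Lambda,I)$ if $\dim M=3$. In particular, this holds for every
member of a generic finite dimensional family of metrics.
\end{theorem}

An analytic metric can have continuous families of minimal hypersurfaces, as the
round sphere does. Here the appropriate conclusion is compactness, and it holds
with no genericity assumption.

\begin{theorem}\label{thm:analytic}
Let $(M,g)$ be a closed real analytic Riemannian manifold of dimension $3$, $4$
or $6$. For all $\Lambda$ and $I$, the hypersurfaces in $\mathcal M_g(\Lambda,I)$
have uniformly bounded second fundamental form, and their areas take only finitely
many values. The same holds for $\mathcal M'_g(\Lambda,I)$ if $\dim M=3$.
\end{theorem}

\begin{corollary}\label{cor:three}
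Let $(M,g)$ be a closed three-manifold. Consider either
\begin{enumerate}[label=(\alph*)]
\item the closed, connected, embedded minimal surfaces of a given genus, assuming
that $g$ has negative sectional curvature, or
\item those of index at most $I$, assuming that $g$ has positive scalar curvature.
\end{enumerate}
If $g\notin\mathcal B(M)$, there are finitely many such surfaces. If $g$ is real
analytic, they have uniformly bounded curvature and finitely many areas.
\end{corollary}

Indeed, the area is bounded in case (a) by the Gauss equation and the
Gauss--Bonnet theorem, and in case (b) by \cite[Theorem 1.3]{CKM}.

In dimensions three and four, the local statement behind these results requires
no bound on index or topology. It says that a stable hypersurface cannot be
doubled, in contrast with unstable ones such as the Clifford torus \cite{KY}.

\begin{theorem}\label{thm:local}
Let $\Sigma$ be a closed, connected, embedded, two-sided stable minimal
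hypersurface in a Riemannian manifold of dimension $3$ or $4$. Suppose that
$\Sigma$ is isolated or that the metric is real analytic. Then for each $\Lambda$
there is a neighborhood of $\Sigma$ in which every closed, connected, immersed
minimal hypersurface of area at most $\Lambda$ covers a normal graph over $\Sigma$.
\end{theorem}

Theorem \ref{thm:analytic} is false for smooth metrics (Proposition
\ref{prop:smooth}). In dimensions five and seven, an isolated stable hypersurface
can be doubled with bounded index (Proposition \ref{prop:even}).

\subsection{Structure of this paper.}
Section \ref{sec:reduction} recalls the finite dimensional reduction of the area
functional and an algebraic test for isolated critical points. Theorem
\ref{thm:isolated} is proved in Section \ref{sec:rare}. Section \ref{sec:necks}
determines when necks can collapse onto a stable hypersurface, and proves the
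remaining theorems. Section \ref{sec:examples} contains the examples and some open
questions. Two auxiliary lemmas are deferred to the appendices.

\subsection{Preliminaries}

Hypersurfaces have dimension $n\geq2$, and $A$ denotes their second fundamental
form. The mean curvature with respect to a unit normal $\nu$ is $H=\Div\nu$. If
$g$ is replaced by $e^{2\phi}g$, it becomes
\begin{equation}\label{eq:conformal}
e^{-\phi}(H+n\,\partial_\nu\phi).
\end{equation}

We use two standard estimates for a closed immersed minimal hypersurface $S$ of
area at most $\Lambda$ that lies in a fixed compact region. Their constants depend
only on the region and on $\Lambda$. By the monotonicity formula, the area of $S$
in a small ball of radius $r$ is at most $Cr^n$, and it is at least $cr^n$ if the
center lies on $S$. Next, put $n_*=\max(n,3)$ and $p=2n_*/(n_*-2)$. The inequality
of Michael and Simon \cite{MS}, applied after embedding the region isometrically in
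a Euclidean space, gives
\begin{equation}\label{eq:sobolev}
\|u\|_{L^p(S)}\leq C\big(\|\nabla u\|_{L^2(S)}+\|u\|_{L^2(S)}\big).
\end{equation}
By H\"older's inequality, there is $a_0>0$ such that the last term may be omitted
whenever $\area\{u\neq0\}\leq a_0$.

For an embedded hypersurface $\Sigma$, let $\widetilde\Sigma$ be $\Sigma$ itself if
it is two-sided, and its two-sided double cover otherwise. The weak compactness
theorems mentioned above read as follows.

\begin{theorem}[\cite{Sh}; \cite{And,Wh87}]\label{thm:weak}
Let $3\leq\dim M\leq7$. Every sequence in $\mathcal M_g(\Lambda,I)$, or in
$\mathcal M'_g(\Lambda,I)$ if $\dim M=3$, has a subsequence converging to a
closed, connected, embedded minimal hypersurface $\Sigma$ with an integer
multiplicity $m\geq1$. The convergence holds for varifolds and in Hausdorff
distance, and it is smooth and graphical away from finitely many points. If $m=1$,
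it is smooth everywhere. If $m\geq2$, then $\widetilde\Sigma$ is stable.
\end{theorem}

The last assertion holds because the normalized distance between the top and
bottom sheets converges to a positive Jacobi field on the complement of a finite
subset of $\widetilde\Sigma$, and finite sets have zero capacity.

\section{A finite dimensional model for nearby minimal immersions}
\label{sec:reduction}

The material in this section is standard. We record it in the form needed later.

\subsection{The reduced area function}

Let $\iota_0:\Sigma^k\to M$ be a minimal immersion for the metric $g_0$. Let $J$
be its Jacobi operator, $K=\ker J$, and $\Pi$ the $L^2$ projection onto $K$. For a
small normal field $w$ of class $C^{2,\alpha}$, put $\iota_w=\exp^{g_0}(w)$. Let
$\mathcal A(g,w)$ be the $g$-area of $\iota_w$, and let $\mathcal H(g,w)$ be its
gradient in $w$ for the fixed $L^2$ product of $g_0$. Thus $\iota_w$ is
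$g$-minimal exactly when $\mathcal H(g,w)=0$.

Since $J$ is invertible on $K^\perp$, for $g$ near $g_0$ and $y\in K$ near $0$
there is a unique small solution $w=w(g,y)$ of
\begin{equation}\label{eq:LS}
\Pi w=y,\qquad(1-\Pi)\mathcal H(g,w)=0;
\end{equation}
see \cite{Si,Wh91}. The \emph{reduced area function} is
$a_g(y)=\mathcal A(g,w(g,y))$. Along a smooth finite dimensional family of metrics
it is smooth in $y$ and in the parameters, and its derivatives depend continuously
on the family. If $g_0$ is real analytic, so is $a_{g_0}$.

Every immersion close to $\iota_0$ is a reparametrization of a unique $\iota_w$,
with $w$ depending continuously on the immersion. Moreover
$\nabla a_g=\Pi\mathcal H$. So the $g$-minimal immersions near $\iota_0$
correspond, up to reparametrization, to the critical points of $a_g$, and a
non-isolated immersion gives a non-isolated critical point.

Given $\phi_1,\dots,\phi_R\in C^\infty(M)$ and $c\in\R^R$, write
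$c\cdot g=e^{2\sum c_j\phi_j}g$. This is an action of $\R^R$ on $\mathcal G(M)$.
Derivatives of $w(c\cdot g,y)$ in $c$ lie in $K^\perp$, while $\mathcal H$ lies in
$K$. Hence
\begin{equation}\label{eq:dc}
\partial_{c_j}a_{c\cdot g}(y)=k\int_\Sigma\phi_j\circ\iota_w\;
d\mathrm{vol}_{\iota_w^*(c\cdot g)},\qquad w=w(c\cdot g,y).
\end{equation}

Suppose that each $\phi_j$ vanishes to order at least $3$ on $\iota_0(\Sigma)$.
Then the Taylor coefficients of $\mathcal A(c\cdot g_0,\,\cdot\,)$ at $w=0$ are
polynomials in $c$, and those of degree at most $2$ do not depend on $c$. Solving
\eqref{eq:LS} order by order, we see that
\begin{equation}\label{eq:wy}
w(c\cdot g_0,y)=y+O(|y|^2),
\end{equation}
and that the Taylor coefficients of $a_{c\cdot g_0}$ at $0$ are polynomials in $c$.

\subsection{An algebraic test for isolated critical points}\label{sec:minors}

Let $\mathcal E$ be the ring of smooth germs at a point, or a ring of formal power
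series over a field of characteristic zero. Let $\m$ be its maximal ideal. For a
finite tuple $G$ of elements of $\mathcal E$, put
\[
\delta_r(G)=\dim\mathcal E/\big((G)+\m^r\big).
\]
This is nondecreasing in $r$, and $\delta_0=0$. If $\delta_r<r$, then
$\delta_j=\delta_{j+1}$ for some $j<r$, and Nakayama's lemma gives
$\m^j\subseteq(G)$. Therefore the ideal $(G)$ has finite codimension if and only if
$\delta_r(G)<r$ for some $r$.

The inequality $\delta_r(G)<r$ is a lower bound for the rank of the matrix that
lists the products of monomials with entries of $G$, modulo $\m^r$. It says that
one of finitely many minors is nonzero, so it is an open condition on a finite jet
of $G$.

When $G=\nabla a$, these minors are universal polynomials in the Taylor
coefficients of $a$ of degree at most $r$. We call them \emph{minors of order $r$},
and write $W(a;y)$ for the value of such a minor $W$ on the Taylor series of $a$ at
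$y$. If $(\nabla a)$ contains a power of $\m$, then $\nabla a$ has no zeros in a
punctured neighborhood of $y$. Hence \emph{all minors vanish at a non-isolated
critical point}.

\section{Metrics with a non-isolated minimal submanifold are rare}
\label{sec:rare}

We first show that a perturbation vanishing to arbitrarily high order suffices to
make some minor nonzero. Repeating this at higher and higher orders yields as many
independent conditions as we wish. A measure estimate then converts these
conditions into a statement about families.

We keep the notation of Section \ref{sec:reduction} and assume that $\iota_0$ is
not isolated, so that $K\neq0$.

\begin{lemma}\label{lem:leading}
Let $r\geq3$. There are finitely many $\phi_j\in C^\infty(M)$, vanishing to order
at least $r$ on $\iota_0(\Sigma)$, such that
\[
\partial_{c_j}a_{c\cdot g_0}(y)=b_j(y)+O(|y|^{e_j+1}).
\]
Here $b_j$ is a homogeneous polynomial of degree $e_j$ that does not depend on $c$,
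and the only common zero of the $b_j$ in $K\otimes\C$ is the origin.
\end{lemma}

\begin{proof}
The function $x\mapsto\#\iota_0^{-1}(\iota_0(x))$ is upper semicontinuous with
positive integer values, so it is locally constant on a dense open set
$\Sigma^\circ$. If $x\in\Sigma^\circ$, all local sheets through $\iota_0(x)$
coincide. Near that point the image is therefore an embedded disc $P$, and
$\iota_0$ has finitely many local inverses $x_1,\dots,x_m:P\to\Sigma$.

Use Fermi coordinates $(q,v)$, where $q\in P$ and $v$ is normal to $P$ at $q$. For
$e\geq r$, $\chi\in C_c^\infty(P)$ and a normal field $\xi$ on $P$, let
$\phi=\chi(q)\langle\xi(q),v\rangle^e$, cut off at a small value of $|v|$. This
function vanishes to order $e$ on all of $\iota_0(\Sigma)$. By \eqref{eq:dc} and
\eqref{eq:wy}, the corresponding derivative of the reduced area has the stated
form, with
\[
b(y)=k\int_P\chi(q)\sum_{i=1}^m\big\langle\xi(q),y(x_i(q))\big\rangle^e\,dq.
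\]

Suppose that $y\in K\otimes\C$ is a zero of all polynomials obtained in this way.
Since $\chi$ is arbitrary, the complex numbers
$z_i=\langle\xi(q),y(x_i(q))\rangle$ satisfy $\sum_iz_i^e=0$ for every $e\geq r$.
Grouping equal nonzero values and using the Vandermonde determinant, we find that
all $z_i$ vanish. So $y=0$ on $\Sigma^\circ$, and hence everywhere. By Hilbert's
basis theorem, finitely many of the polynomials already have no other common zero.
\end{proof}

The next step is a version of Bertini's theorem for formal power series.

\begin{lemma}\label{lem:bertini}
Let $r\geq3$. There are a function $\phi\in C^\infty(M)$, vanishing to order at
least $r$ on $\iota_0(\Sigma)$, and a minor $W$, such that
$s\mapsto W(a_{e^{2s\phi}g_0};0)$ is a nonzero polynomial.
\end{lemma}

\begin{proof}
Take the functions $\phi_j$ of Lemma \ref{lem:leading}. It is enough to find a
minor $W$ for which the polynomial $c\mapsto W(a_{c\cdot g_0};0)$ is nonzero. We
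can then take $\phi=\sum c_j^0\phi_j$, where $c^0$ is a real point at which this
polynomial does not vanish.

Suppose there is no such minor. Let $F$ be an algebraic closure of the field of
rational functions $\C(c)$, and regard the Taylor series of
$a_{c\cdot g_0}-a_{g_0}(0)$ at $0$ as an element $\hat a\in F[[y]]$. It has no
constant term. All its minors vanish, so $F[[y]]/(\nabla_y\hat a)$ has positive
Krull dimension. Choose a quotient of this ring which is a one-dimensional domain.
Its normalization is isomorphic to $F[[\tau]]$. We obtain a formal arc
\[
y(\tau)=\tau^\beta y_0+O(\tau^{\beta+1}),\qquad\beta\geq1,\quad
0\neq y_0\in K\otimes F,
\]
along which $\nabla_y\hat a$ vanishes. Differentiation in $\tau$ shows that
$\hat a(y(\tau))=0$.

Since $F$ has characteristic zero, $\partial_{c_j}$ extends to a derivation of $F$.
Apply it to the coefficients of the last identity. The chain rule gives
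\[
0=(\partial_{c_j}\hat a)(y(\tau))
+\nabla_y\hat a(y(\tau))\cdot\partial_{c_j}y(\tau)
=(\partial_{c_j}\hat a)(y(\tau)).
\]
The coefficient of $\tau^{\beta e_j}$ on the right is $b_j(y_0)$. So all $b_j$
vanish at $y_0$. By the Nullstellensatz, the ideal they generate contains a power
of each coordinate. This forces $y_0=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:conditions}
For every $R\geq1$ there are $\phi_1,\dots,\phi_R\in C^\infty(M)$, minors
$W_1,\dots,W_R$ and an open neighborhood $\mathcal O$ of $(g_0,0)$ in
$\mathcal G(M)\times K$ with the following property. If
\[
G(g,y)=\big(W_1(a_g;y),\dots,W_R(a_g;y)\big),
\]
then for each $(g,y)\in\mathcal O$ the germ of $c\mapsto G(c\cdot g,y)$ at $c=0$
generates an ideal of finite codimension.
\end{proposition}

\begin{proof}
Choose the pairs $(\phi_i,W_i)$ successively by Lemma \ref{lem:bertini}. At each
step require the order of vanishing of $\phi_i$ to exceed the orders of
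$W_1,\dots,W_{i-1}$.

Consider the polynomials $P_i(c)=W_i(a_{c\cdot g_0};0)$. By \eqref{eq:dc} and
\eqref{eq:wy}, $P_i$ depends only on $c_1,\dots,c_i$. By construction,
$P_i(0,\dots,0,c_i)$ is not identically zero. Thus, for small $c\in\C^R$, the
equation $P_1=0$ forces $c_1=0$, then $P_2=0$ forces $c_2=0$, and so on. By the
local Nullstellensatz, $(P_1,\dots,P_R)$ has finite codimension at the origin. This
is the assertion at $(g_0,0)$. It persists nearby because the condition
$\delta_r<r$ of Section \ref{sec:minors} is open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isolated}]
Fix the parameter manifold $X$. For each $\Sigma$, let $\mathcal Z_\Sigma$ be the
set of pairs $(g,\iota)$ in which $\iota:\Sigma\to M$ is a non-isolated $g$-minimal
immersion. Given $(g_0,\iota_0)\in\mathcal Z_\Sigma$, apply Proposition
\ref{prop:conditions} with $R>\dim X+\dim K$. Choose a closed neighborhood
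$\mathcal U$ of $g_0$ and a compact ball $D\subseteq K$ around $0$ with
$\mathcal U\times D\subseteq\mathcal O$. The set
\[
\mathcal C=\{g\in\mathcal U:\ G(g,y)=0\text{ for some }y\in D\}
\]
is closed. It contains the metric of every pair in $\mathcal Z_\Sigma$ close to
$(g_0,\iota_0)$, because minors vanish at non-isolated critical points.

Each $\mathcal Z_\Sigma$ is second countable, and there are countably many
diffeomorphism types of $\Sigma$. So countably many sets $\mathcal C$ cover
$\mathcal B(M)$. It remains to show that, for each of them and each compact
$X'\subseteq X$, the open set of families $\gamma$ with
$\gamma(X')\cap\mathcal C=\varnothing$ is dense.

Let $\gamma$ be any family. The map $(x,y,c)\mapsto G(c\cdot\gamma(x),y)$ is smooth
on the open set where $(c\cdot\gamma(x),y)\in\mathcal O$. Since $c\cdot g$ is a
group action, Proposition \ref{prop:conditions} shows that at every point of this
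set, its germ in the variable $c$ generates an ideal of finite codimension. The
pair $(x,y)$ ranges over a manifold of dimension less than $R$. By Lemma
\ref{lem:null}, the values of $c$ that occur in zeros of this map form a null set.
So there are arbitrarily small $c$ for which the family $c\cdot\gamma$ misses
$\mathcal C$.

Only conformal perturbations were used, so the same proof applies in a conformal
class.
\end{proof}

\section{Necks collapsing onto a stable hypersurface}\label{sec:necks}

Near a stable minimal hypersurface there is a foliation by hypersurfaces of
constant mean curvature $h(t)$. Roughly speaking, necks of height $d$ exert a force
of order at least $d^{n_*-1}$ on the sheets they join, and this force has to be
balanced by $h$. We make this precise and then return to the global theorems.

\subsection{A foliation and a first variation inequality}

Let $\Sigma$ be a closed, connected, embedded, two-sided stable minimal
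hypersurface in a Riemannian manifold of dimension $n+1$, which need not be closed.
The following construction is well known; compare \cite{BBN,So}.

\begin{lemma}\label{lem:foliation}
A neighborhood $U$ of $\Sigma$ is foliated by normal graphs $\Sigma_t$,
$|t|<\varepsilon$, of constant mean curvature $h(t)$, with $\Sigma_0=\Sigma$ and
$h'(0)\geq0$. The normal points in the direction of increasing $t$. If $\Sigma$ is
isolated or the metric is real analytic, then for small $\varepsilon$
\begin{equation}\label{eq:tame}
\text{either $h\equiv0$, or $h$ vanishes only at $t=0$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $L=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$. Let $\lambda\geq0$ be the first
eigenvalue of $-L$ and $e>0$ a first eigenfunction. Write $H(w)$ for the mean
curvature of the normal graph of $w\in C^{2,\alpha}(\Sigma)$. The map
$(w,h)\mapsto(H(w)-h,\int we)$ has linearization $(-Lw-h,\int we)$ at the origin,
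which is Fredholm of index zero. If $(w,h)$ is in its kernel, then
$h\int e=\lambda\int we=0$. So $h=0$ and $w\in\ker L\cap e^\perp=0$.

The inverse function theorem now gives $w_t$ and $h(t)$ with $H(w_t)=h(t)$ and
$\int w_te=t$. The derivative $\dot w$ at $t=0$ satisfies $-L\dot w=h'(0)$, and
$h'(0)\int e=\lambda$. If $\lambda=0$, then $\dot w$ is a positive multiple of $e$.
If $\lambda>0$, then $\dot w>0$ by the maximum principle. In both cases the graphs
foliate a neighborhood of $\Sigma$.

Zeros of $h$ give minimal leaves, and $h$ is real analytic if the metric is. This
proves \eqref{eq:tame}.
\end{proof}

Shrinking $\varepsilon$, we assume that the foliation extends beyond the compact
set $\overline U$. Regard $t$ as a function on $U$ and put
$Z=\nabla t/|\nabla t|^2$. The flow of $Z$ identifies $U$ with
$\Sigma\times(-\varepsilon,\varepsilon)$ in such a way that
\[
g=\rho^2dt^2+g_t,\qquad Z=\partial_t=\rho\,\nu,
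\]
where $\nu$ is the unit normal of the leaves. Let $\pi:U\to\Sigma$ be the
projection.

Let $S$ be a closed immersed minimal hypersurface in $U$, with local unit normal
$\nu_S$. Define its \emph{tilt} $\theta\in[0,1]$ by
$\theta^2=1-\langle\nu_S,\nu\rangle^2$. Then $|\nabla^St|=\theta/\rho$ and
$\langle\nabla^St,Z\rangle=\theta^2$. The tensor
$Q=\frac12\mathcal L_Zg=\rho\,\partial_t\rho\,dt^2+\frac12\partial_tg_t$ has no
mixed terms, so $Q(\nu_S,\nu_S)=Q(\nu,\nu)+O(\theta^2)$. Its trace along a leaf is
$\rho h$. Since $\Div_SZ=\tr Q-Q(\nu_S,\nu_S)$, we get
\begin{equation}\label{eq:div}
\Div_SZ=\rho\,h(t)+b\,\theta^2,\qquad|b|\leq C_0,
\end{equation}
where $C_0$ does not depend on $S$. It is essential that there is no term linear in
$\theta$.

The first variation formula for the field $\Phi(t)Z$ reads
\begin{equation}\label{eq:first}
\int_S\Big(\Phi'(t)\,\theta^2+\Phi(t)\big(\rho\,h(t)+b\,\theta^2\big)\Big)=0.
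\end{equation}
For a continuous function $\psi\geq0$, define
\[
\Phi_+(t)=\int_{-\varepsilon}^te^{C_0(t-s)}\psi(s)\,ds,\qquad
\Phi_-(t)=-\int_t^\varepsilon e^{C_0(s-t)}\psi(s)\,ds.
\]
Both satisfy $\Phi'=\psi+C_0|\Phi|$. Hence \eqref{eq:first} implies
\begin{equation}\label{eq:flux}
\int_S\psi(t)\,\theta^2\leq-\int_S\Phi_\pm(t)\,\rho\,h(t).
\end{equation}

\subsection{The order of vanishing forced by a neck}

We say that a sequence of hypersurfaces $S_i$ has \emph{finitely many necks} if
there are sets $P_i\subseteq S_i$ of bounded cardinality and a constant $C$ with
\begin{equation}\label{eq:necks}
|A_{S_i}|(x)\,\min\{1,\dist(x,P_i)\}\leq C\qquad\text{for all }x\in S_i.
\end{equation}
By Lemma \ref{lem:curvature}, sequences in $\mathcal M_g(\Lambda,I)$ have this
property.

\begin{proposition}\label{prop:order}
Assume \eqref{eq:tame}. Let $S_i$ be closed, connected, immersed minimal
hypersurfaces in $U$ of area at most $\Lambda$. Suppose that $t$ is nonconstant on
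each $S_i$ and that $d_i=\max_{S_i}|t|\to0$.
\begin{enumerate}[label=(\alph*)]
\item The function $h$ vanishes at $0$ to a finite odd order $\ell$, and
$3\leq\ell\leq n-1$. In particular, $n\geq4$.
\item If the $S_i$ are embedded and have finitely many necks, then $\ell=n-1$. In
particular, $n$ is even.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $i$. Constants do not depend on it. Write $t(S)=[t_-,t_+]$.

\emph{Step 1: $h$ changes sign.} Suppose that $h\geq0$ on $(s,t_+)$ for some
$s\in(t_-,t_+)$. Apply \eqref{eq:flux} with $\Phi_+$ and a function $\psi$ that is
positive exactly to the right of $s$. It gives $\theta=0$ on $\{t>s\}$. Then
$\{t=t_+\}$ is open and closed in $S$, which is impossible. So $h$ takes negative
values arbitrarily close to $t_+$ from the left. Using $\Phi_-$, we see likewise
that it takes positive values arbitrarily close to $t_-$ from the right.

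By \eqref{eq:tame}, it follows that $t_-<0<t_+$ and that $t\,h(t)<0$ for $t\neq0$.
Since $h'(0)\geq0$, the order $\ell$ of $h$ at $0$ is either infinite, or odd and
at least $3$. Note also that $t_+-t_-\geq d$.

\emph{Step 2: the upper bound for $\ell$.} Put $\eta=\max_{|t|\leq d}|h(t)|$. By
\eqref{eq:flux} and the area bound,
\begin{equation}\label{eq:flux2}
\int_S\psi(t)\,\theta^2\leq C\eta\int_\R\psi(s)\,ds.
\end{equation}
Divide $[t_-,t_+]$ into $\lceil\Lambda/a_0\rceil$ equal intervals. The interior of
one of them has a preimage in $S$ of area at most $a_0$. Let $\chi$ be a smooth
cutoff function supported in that interior and equal to $1$ on its middle third,
with $|\chi'|\leq C/d$. Put $u=\chi(t)$. Taking $\psi=(\chi')^2$ in
\eqref{eq:flux2} gives
\[
\int_S|\nabla u|^2\leq C\eta/d.
\]

Since $S$ is connected, it has a point at the middle height of the interval. We
have $u=1$ on a ball of radius $cd$ around that point, so
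$\area\{u=1\}\geq cd^n$. The Sobolev inequality \eqref{eq:sobolev}, without its
last term, yields $d^{2n/p}\leq C\eta/d$. The exponent $2n/p$ equals $n-2$ if
$n\geq3$ and $2/3$ if $n=2$. In both cases $\eta\geq cd^{n_*-1}$. As $d\to0$, we
conclude that $\ell\leq n_*-1$. Together with $\ell\geq3$, this proves (a).

\emph{Step 3: two integral estimates.} Since $\eta\leq Cd^\ell$, the inequality
\eqref{eq:flux2} gives
\begin{equation}\label{eq:tilt}
\int_S\theta^2\leq Cd^{\ell+1}.
\end{equation}
Next take $\Phi=|t|^{q-2}t$ with $q\geq2$ in \eqref{eq:first}. Using
$|h(t)|\leq C|t|$ and $C_0d\leq\frac12$, we obtain
$\int_S\big|\nabla|t|^{q/2}\big|^2\leq Cq\int_S|t|^q$. Moser iteration with
\eqref{eq:sobolev} now gives
\begin{equation}\label{eq:moser}
d\leq C\|t\|_{L^2(S)}.
\end{equation}

\emph{Step 4: the outer sheets.} From now on assume the hypotheses of (b). For a
large constant $\kappa$, let $\Omega\subseteq\Sigma$ be the set of points at
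distance more than $\kappa d$ from $\pi(P_i)$. Let $x\in S\cap\pi^{-1}(\Omega)$,
and follow a unit speed geodesic of $S$ from $x$ for a length $\sqrt\kappa\,d$. It
stays at distance at least $c\kappa d$ from $P_i$. So, for small $d$,
\eqref{eq:necks} bounds the second derivative of $t$ along it by $C/(\kappa d)$.
Since $|t|\leq d$, Taylor's formula shows that $|\nabla^St|(x)\leq C/\sqrt\kappa$.
Here $c$ and $C$ do not depend on $\kappa$. Fix $\kappa$ so large that
$\theta\leq\frac12$ over $\Omega$.

Then $\pi:S\cap\pi^{-1}(\Omega)\to\Omega$ is a proper local diffeomorphism. Because
$S$ is embedded, the highest points of the fibers form an open and closed subset
$T^+$ of $S\cap\pi^{-1}(\Omega)$. It is the graph $t=w^+$ over a union of
components of $\Omega$, with $|\nabla w^+|\leq C\theta$. The lowest points define
$T^-$ and $w^-$ in the same way.

Pass to a subsequence along which $\pi(P_i)$ converges to a finite set, possibly
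empty. Remove discs of small radius $r$ around its points from $\Sigma$, and call
the resulting connected domain $\Omega_r$. For large $i$ we have
$\Omega_r\subseteq\Omega$, and the part of $S$ over the removed discs has area at
most $Cr^n$. The total area of $S$ lies between $c$ and $\Lambda$. So for small $r$
the number of sheets over $\Omega_r$ is positive and uniformly bounded.

By \eqref{eq:tilt} and the Poincar\'e inequality, along a further subsequence the
functions $w^\pm/d$ converge in every $L^2(\Omega_r)$ to constants
$c^\pm\in[-1,1]$. All other sheets lie between $T^-$ and $T^+$. If both constants
were zero, we would therefore have $\|t\|_{L^2(S)}=o(d)$, contrary to
\eqref{eq:moser}. Say $c^+\neq0$; the other case is identical.

\emph{Step 5: the lower bound for $\ell$.} Choose $\zeta:\Sigma\to[0,1]$ that
vanishes within distance $2\kappa d$ of $\pi(P_i)$ and equals $1$ beyond distance
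$3\kappa d$, with $|\nabla\zeta|\leq C/d$. The field $(\zeta\circ\pi)Z$ has compact
support on $T^+$. The first variation formula on $T^+$, together with
\eqref{eq:div} and \eqref{eq:tilt}, gives
\[
\Big|\int_{T^+}(\zeta\circ\pi)\,\rho\,h(t)\Big|
\leq C\int_S\theta^2+C\int_\Sigma|\nabla\zeta|\leq Cd^{\ell+1}+Cd^{n-1}.
\]
Write $h(t)=\beta t^\ell+O(t^{\ell+1})$ with $\beta\neq0$. The area element of the
graph $T^+$ is bounded and converges in measure to that of $\Sigma$. By dominated
convergence,
\[
d^{-\ell}\int_{T^+}(\zeta\circ\pi)\,\rho\,h(t)\longrightarrow
\beta\,(c^+)^\ell\int_\Sigma\rho\neq0.
\]
Hence $\ell\geq n-1$, which proves (b).
\end{proof}

\subsection{Proofs of the finiteness and compactness theorems}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Here $n\leq3$, so by Proposition \ref{prop:order}(a) there is no sequence as in
that proposition. Thus, in a thin enough neighborhood of $\Sigma$, the function $t$
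is constant on every hypersurface under consideration. Such a hypersurface covers a
leaf $\Sigma_t$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:finite} and \ref{thm:analytic}]
Let $n\in\{2,3,5\}$, and let $g$ be real analytic or outside $\mathcal B(M)$. Take
any sequence $S_i$ in $\mathcal M_g(\Lambda,I)$, or in $\mathcal M'_g(\Lambda,I)$
if $n=2$. Pass to a subsequence converging to $\Sigma$ with multiplicity $m$, as in
Theorem \ref{thm:weak}. We claim that, for large $i$, the hypersurface $S_i$ is
covered once or twice by a minimal immersion $\iota_i$, and that the $\iota_i$
converge smoothly to a minimal immersion $\iota$ with image $\Sigma$.

If $m=1$, this is part of Theorem \ref{thm:weak}. Let $m\geq2$, so that
$\widetilde\Sigma$ is stable. The covering $\iota:\widetilde\Sigma\to\Sigma$
extends to a covering of a tubular neighborhood, in which $\widetilde\Sigma$ is
embedded and two-sided. Either the lifted metric is analytic, or $\iota$ is
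isolated. So \eqref{eq:tame} holds for $\widetilde\Sigma$.

For large $i$, choose a component $\widetilde S_i$ of the preimage of $S_i$. These
components are embedded, have area at most $2\Lambda$, and lie in shrinking
neighborhoods of $\widetilde\Sigma$. If $n=5$, they have finitely many necks,
because the estimate of Lemma \ref{lem:curvature} lifts to the cover. By
Proposition \ref{prop:order}, part (a) for $n=2,3$ and part (b) for $n=5$, the
function $t$ is constant on $\widetilde S_i$ for all large $i$. Thus
$\widetilde S_i$ is a leaf $\widetilde\Sigma_{t_i}$ with $t_i\to0$, and the claim
follows.

If $g\notin\mathcal B(M)$, then $\iota$ is isolated, so $S_i=\Sigma$ for large $i$.
Every sequence thus has a constant subsequence. With Theorem \ref{thm:isolated},
this proves Theorem \ref{thm:finite}.

If $g$ is analytic, the claim shows that every sequence has a subsequence with
bounded curvature, which gives the uniform bound. The reduced area function of
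$\iota$ is real analytic, and hence constant on its critical set near $0$. So
$\iota_i$ and $\iota$ have the same area for large $i$. Every sequence therefore
has a subsequence of constant area, and the set of areas is finite.
\end{proof}

\section{Examples and open questions}\label{sec:examples}

Both examples are conformal to the flat metric on $\mathbb T^n\times\R/\mathbb Z$,
where $\mathbb T^n=\R^n/(10\mathbb Z)^n$. We write $(x,z)$ for the coordinates and
$r$ for the distance from $x$ to the origin. Fix a smooth function $\chi(r)$ that
equals $1$ for $r\leq1$ and $0$ for $r\geq2$.

\subsection{An example with shrinking necks: A smooth three-torus}

\begin{proposition}\label{prop:smooth}
There is a smooth metric on the three-torus with a sequence of embedded minimal
surfaces of genus two, bounded area and unbounded curvature.
\end{proposition}

\begin{proof}
For small $\tau>0$, put $d=\tau\log(2/\tau)$ and
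\[
w=d+\chi(r)\big(\tau\operatorname{arccosh}(r/\tau)-d\big),\qquad r\geq\tau.
\]
The graphs $z=\pm w$ form a smooth embedded surface $S_\tau$ of genus two. It is a
catenoid for $r\leq1$ and flat for $r\geq2$. On $r\geq\frac12$ we have
$w-d=O(\tau)$ in every $C^j$ norm. So the mean curvature $H(x)$ of the upper graph,
for the upward normal, is $O(\tau)$ in every $C^j$ norm, and it is supported in
$1\leq r\leq2$. Define
\[
\phi_\tau(x,z)=-\frac{(z^2-w^2)\,H}{4w\sqrt{1+|\nabla w|^2}},
\]
extended by zero to $r\leq1$. Then $H+2\partial_\nu\phi_\tau=0$ on the upper graph.
By \eqref{eq:conformal} and symmetry in $z$, the surface $S_\tau$ is minimal for
the conformal factor $e^{2\phi_\tau}$. Moreover $\phi_\tau=O(1/|\log\tau|)$ in
every $C^j$ norm.

Choose disjoint slabs $|z-z_j|<\delta_j$, and cutoff functions $\beta_j(z)$
supported in them and equal to $1$ near $z_j$. Choose $\tau_j\to0$ so small that
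the translate of $S_{\tau_j}$ by $z_j$ lies where $\beta_j=1$, and that
$\beta_j(z)\phi_{\tau_j}(x,z-z_j)$ has $C^j$ norm at most $2^{-j}$. The sum $\phi$
of these functions is smooth, and all the translated surfaces are minimal for the
conformal factor $e^{2\phi}$. The metric is flat near their necks, where the
curvature has order $1/\tau_j$.
\end{proof}

\subsection{Doublings of an isolated hypersurface: Dimensions five and seven}

The next example shows that the case left over by Proposition \ref{prop:order}
occurs.

\begin{proposition}\label{prop:even}
Let $n\geq4$ be even. There is a smooth metric on the $(n+1)$-torus with an
isolated, two-sided, stable minimal hypersurface $\Sigma$ which is the limit, with
multiplicity two, of connected embedded minimal hypersurfaces of bounded area and
index.
\end{proposition}

\begin{proof}
Let $T=\int_1^\infty(s^{2n-2}-1)^{-1/2}ds$ and
\[
w_\tau=T\tau-\chi(r)\int_r^\infty
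\frac{\tau^{n-1}\,ds}{\sqrt{s^{2n-2}-\tau^{2n-2}}},\qquad r\geq|\tau|.
\]
For small $\tau>0$, the graphs $z=\pm w_\tau$ form a connected embedded
hypersurface $S_\tau$, which is a catenoid for $r\leq1$. Since $n$ is even,
$w_{-\tau}=-w_\tau$. Over $r>\frac12$, the upper and lower graphs are therefore
leaves of one smooth foliation $z=w_\tau$ of a neighborhood of $z=0$.

Let $\nu$ and $H$ be the upward normal and the mean curvature of its leaves. The
function $H$ is supported in $1\leq r\leq2$ and has the form
$z^{n-1}H_0(x)+O(z^n)$. By the divergence theorem, its integral over the leaf
$\tau$ with respect to $dx$ is $|\mathbb S^{n-1}|\tau^{n-1}$. Hence
$\int H_0\,dx>0$. Solve
\[
n\,\partial_\nu\phi=-H,\qquad\phi|_{z=0}=0
\]
along the integral curves of $\nu$. For small $z$ the solution vanishes where
$r<\frac34$. Extend it by zero, and cut it off away from $z=0$. By
\eqref{eq:conformal}, every $S_\tau$ with small $\tau$ is minimal for the conformal
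factor $e^{2\phi}$. These hypersurfaces converge to $\Sigma=\{z=0\}$ with
multiplicity two. The integrals $\int_{S_\tau}(1+|A|)^n$ are bounded, and a
constant multiple of this integral bounds the index \cite{CT}.

We have $\phi=-n^{-2}z^nH_0+O(z^{n+1})$. So $\Sigma$ is minimal with Jacobi
operator $\Delta$, and in particular stable. After rescaling $t$, the leaves of
Lemma \ref{lem:foliation} are graphs $z=t+O(t^2)$. The flat mean curvature of a
graph over $\mathbb T^n$ has integral zero with respect to $dx$. Integrating the
equation for constant mean curvature and using \eqref{eq:conformal}, we find
\[
h(t)=-\frac{t^{n-1}}{|\mathbb T^n|}\int H_0\,dx+O(t^n).
\]
Thus $0$ is an isolated zero of $h$. By the uniqueness in the inverse function
theorem, every minimal graph close to $\Sigma$ is one of these leaves. So $\Sigma$
is isolated.
\end{proof}

\subsection{Open questions}

\begin{question}
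In dimensions five and seven, do the metrics for which some
$\mathcal M_g(\Lambda,I)$ is infinite form a set of infinite codimension?
\end{question}

Our proof reduces this to limits at which $h$ vanishes to order exactly $n-1$.
There the force of the necks and the mean curvature of the leaves are of the same
order. One would have to understand their balance to all orders in the neck size.

\begin{question}
Does Theorem \ref{thm:analytic} fail in dimensions five and seven?
\end{question}

The metric of Proposition \ref{prop:even} is flat near the neck but not everywhere,
so it is not analytic.

\appendix

\section{Smooth equations of finite multiplicity}

\begin{lemma}\label{lem:null}
Let $G$ be a finite tuple of smooth functions on an open subset of
$\R^q\times\R^R$, where $q<R$. Suppose that at each zero $(x,c)$ of $G$, the germ
of $G(x,\cdot)$ at $c$ generates an ideal of finite codimension. Then the
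projection of $G^{-1}(0)$ to $\R^R$ has measure zero.
\end{lemma}

\begin{proof}
It suffices to work near one zero. Let $\mathcal E_{x,c}$ be the ring of smooth
germs there, and $\mathcal E_x$ the subring of germs that depend only on $x$, with
maximal ideal $\m_x$. Put $Q=\mathcal E_{x,c}/(G)$. By hypothesis, $Q/\m_xQ$ is
finite dimensional. Malgrange's preparation theorem \cite{Ma} says that $Q$ is then
a finitely generated $\mathcal E_x$-module.

By the Cayley--Hamilton theorem, for each coordinate $c_i$ there is a monic
polynomial $P_i(x,c_i)$, with coefficients in $\mathcal E_x$, that lies in $(G)$.
It vanishes on $G^{-1}(0)$ near our point. At each zero of $P_i$ there is $j\geq0$
with $\partial_{c_i}^jP_i=0$ and $\partial_{c_i}^{j+1}P_i\neq0$. By the implicit
function theorem, the zero set of $P_i$ is covered by countably many graphs
$c_i=\gamma_i(x)$ of smooth functions on open subsets of $\R^q$. Hence $G^{-1}(0)$
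is locally covered by countably many smooth graphs $c=\gamma(x)$. The image of each
$\gamma$ has measure zero because $q<R$.
\end{proof}

\section{Curvature bounds away from finitely many points}

The following estimate is known; compare \cite{CKM}. We include the short proof.

\begin{lemma}\label{lem:curvature}
Let $3\leq\dim M\leq7$. There is a constant $C=C(M,g,\Lambda)$ such that each
$S\in\mathcal M_g(\Lambda,I)$ contains a set $P$ of at most $I$ points with
$|A|(x)\min\{1,\dist(x,P)\}\leq C$ for all $x\in S$.
\end{lemma}

\begin{proof}
Fix $r_0>0$ below the injectivity radius of $M$. For $x\in S$, let $r(x)$ be the
largest $r\leq r_0$ such that $S\cap B_r(x)$ is stable. This function is positive
and continuous. An embedded hypersurface in a ball is two-sided, and the area
ratios of $S$ are bounded. So the curvature estimate of Schoen and Simon \cite{SS}
for stable hypersurfaces gives $|A|(x)\leq C/r(x)$.

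Put $Y_1=\{r\leq r_0/4\}$. As long as the compact set $Y_j$ is nonempty, let $p_j$
minimize $r$ on it, and put
\[
Y_{j+1}=\{x\in Y_j:\dist(x,p_j)\geq4r(x)\}.
\]
The numbers $r(p_j)$ are nondecreasing, so the balls $B_{2r(p_j)}(p_j)$ are
disjoint. In each of them $S$ is unstable. The process therefore stops after at
most $I$ points have been chosen. Let $P$ be the set of these points. Every
$x\in S$ then satisfies $r(x)\geq\frac14\min\{r_0,\dist(x,P)\}$.
\end{proof}

\end{document}
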